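# A short proof of Kittle's criterion for absolutely continuous Furstenberg measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kittle proved that the Furstenberg measure of a finitely supported random walk on $\mathrm{PSL}_2(\mathbb R)$ is absolutely continuous when the ratio of entropy to Lyapunov exponent is large in terms of the separation rate. We give a short proof, which also gives a stronger theorem. The non-degeneracy hypothesis and the norm bound are not needed, the constant is absolute and explicit, and a squared logarithm becomes a logarithm.

## 1. Introduction

Let $\mu$ be a finitely supported probability measure on $\mathrm{PSL}_2(\mathbb R)$. We assume throughout that $\mu$ is *Zariski dense*: its support preserves no nonempty finite subset of $P^1(\mathbb R)$ and lies in no compact subgroup. Its *Furstenberg measure* is the unique probability measure $\nu$ on $P^1(\mathbb R)$ with $\mu*\nu=\nu$. Write $H$ for Shannon entropy. The Lyapunov exponent and the random walk entropy are
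$$\chi=\lim_n \frac1n\int\log\|g\|\,d\mu^{*n}(g),\qquad h=\lim_n\frac{H(\mu^{*n})}{n}=\inf_n\frac{H(\mu^{*n})}{n}.$$
Fix a left-invariant Riemannian distance $d$. Let $\Delta_n$ be the least distance between distinct elements of $\bigcup_{1\le m\le n}\operatorname{supp}\mu^{*m}$. The *splitting rate* is $M_\mu=\limsup_n\Delta_n^{-1/n}$.

### Previous results

Bárány, Pollicott and Simon [BPS] and Bourgain [Bo] showed that $\nu$ can be absolutely continuous. Hochman and Solomyak [HS] proved that $\dim\nu=\min\{1,h/2\chi\}$ under exponential separation. The main theorem of [Ki] is the following criterion.

**Theorem A (Kittle).** *For all $R>1$, $\alpha_0\in(0,1/3)$ and $t>0$ there is $C>0$ with the following property. Suppose that $\|g\|\le R$ on $\operatorname{supp}\mu$, that every arc of length $t$ has $\nu$-measure at most $\alpha_0$, that $M_\mu<\infty$, and that*
$$\frac h\chi>C\Big(\max\Big\{1,\log\frac{\log M_\mu}{h}\Big\}\Big)^2.$$
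*Then $\nu$ is absolutely continuous.*

Kittle and Kogler extended the entropy part of the proof to Lie groups [KK2], carried the method over to self-similar measures [KK1], and simplified it for Bernoulli convolutions [KK3]. I know of no proof of Theorem A other than the original one.

### What is new

**Theorem 1.** *Let $L\ge h>0$. Suppose that $d(g,g')\ge e^{-Ln}$ for all large $n$ and all distinct $g,g'\in\operatorname{supp}\mu^{*n}$. If*
$$\frac h\chi\ge 1000\,\log\frac{30L}{h},\tag{1}$$
*then $\nu$ is absolutely continuous.*

If $M_\mu<\infty$ we may take $L=\frac32\max\{h,\log M_\mu\}$. Since $\log45<4$, condition (1) then follows from
$$\frac h\chi\ge5000\,\max\Big\{1,\log\frac{\log M_\mu}{h}\Big\}.$$
So **Theorem 1 implies Theorem A, with $C=5000$ for all $R,\alpha_0,t$.**

The proof lets the walk act on vectors in $\mathbb R^2$. Entropy and separation supply "twins": pairs of random words with the same law and very close products. We exchange words for their twins according to fair coin tosses. This moves the final direction by a Bernoulli sum, whose Fourier transform is a product of cosines. Three points make the argument short.

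1. Displacements are measured by area, which $\mathrm{SL}_2(\mathbb R)$ preserves, so they add up. The elementary estimate (2) below replaces the Cartan decomposition estimates and the multivariable Taylor expansion of [Ki].
2. By the Riemann–Lebesgue lemma, we need the distance between twins only up to a factor $D$, which may be arbitrarily large. Fano's inequality then replaces the theory of differential entropy and variance on the group. This is also the source of the improvements in the statement.
3. One application of Plancherel's theorem replaces detail, order $k$ detail, and the Berry–Esseen and Cramér estimates.

No result of [Ki] is used. We quote only the three classical theorems (F1)–(F3) below, on versions of which [Ki] also relies. They hold for every finitely supported Zariski dense $\mu$, including those for which $\nu$ is singular.

**Credit.** The overall plan is Kittle's, building on Hochman [Ho] and Varjú [Va]: find randomness at fine scales from an entropy gap, position blocks by stopping times, and use a geometric sequence of block lengths. The use of renewal theory, and the way we make it uniform, also follow [Ki]. Two-point decompositions appear in [Va]. Li [Li] derived Fourier decay from renewal theory. Lindenstrauss and Varjú [LV] used Littlewood–Paley pieces to prove absolute continuity of self-similar measures.

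## 2. The walk on vectors

Lift each atom of $\mu$, and the metric, to $G=\mathrm{SL}_2(\mathbb R)$. This changes neither $\nu$ nor $\chi$. It preserves the separation hypothesis and the inequality $H(\mu^{*n})\ge hn$. From now on $\mu$ is a measure on $G$.

Let $S_n=\gamma_n\cdots\gamma_1$, where the $\gamma_t$ are independent with law $\mu$. Put $R=\max_{\gamma\in\operatorname{supp}\mu}\|\gamma\|$, so that one step changes the length of a vector by a factor in $[R^{-1},R]$. Identify $\mathbb R^2$ with $\mathbb C$, and $P^1(\mathbb R)$ with $\mathbb R/\pi\mathbb Z$ through the argument. On $V=(\mathbb R^2\setminus\{0\})/\pm1$, in polar coordinates, define
$$d\lambda=\frac1\chi\,d\nu(\theta)\,\frac{dr}{r}.$$

**(F1)** (Furstenberg; see [BL, Part A, Ch. II].) The stationary probability measure $\nu$ is unique and has no atoms, and $\chi>0$.

**(F2)** (Le Page's large deviation theorem; see [BL, Part A, §V.6] or [BQ, Ch. 13–14].) There are $C,c>0$ such that, for all $n$ and all unit vectors $x$,
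$$\mathbb P(\|S_n\|>e^{2\chi n})+\mathbb P(|S_nx|<e^{\chi n/2})\le Ce^{-cn}.$$

**(F3)** (Kesten's renewal theorem [Ke], in the form of [GL, Theorem B].) For each $x\ne0$, the Radon measures $\sum_{n\ge0}\operatorname{Law}(rS_nx)$ on $V$ converge vaguely to $\lambda$ as $r\downarrow0$.

As usual, vague convergence extends to bounded Borel functions of compact support that are continuous $\lambda$-almost everywhere.

Write $v\wedge w=\det(v,w)=|v|^2\operatorname{Im}(w/v)$. For $\gamma\in\operatorname{supp}\mu$ and $v\neq0$,
$$\gamma v\wedge\gamma w=v\wedge w,\qquad\Big|\frac{\gamma w}{\gamma v}-\frac wv\Big|\le2R^2\,\frac{|v\wedge w|}{|v|^2}.\tag{2}$$
Indeed, if $w/v=a+ib$, the difference equals $b\,\big(\gamma(iv)/\gamma v-i\big)$.

We use the following observation twice. It holds because $|\log|1+\zeta||\le2|\zeta|$ for $|\zeta|\le\frac12$.

> $(*)$ If $|w_t/v_t-1|\le\eta\le\frac12$ and $\big|\log|v_t|-\log T\big|>2\eta$ for all $t$, then the sequences $(v_t)$ and $(w_t)$ first reach modulus at least $T$ at the same time.

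For $0<|v|<1$, let $X(v)$ be the first point of the walk $(S_nv)$ of modulus at least $1$. It exists almost surely by (F2), and $1\le|X(v)|\le R$.

**Lemma 2.** *As $v\to0$, the law of $X(v)$ on $V$ converges weakly to a probability measure $\kappa$ with $\kappa\le\lambda$.*

*Proof.* First let $v=rx$ with $x$ fixed. Given $\varphi\in C_c(V)$, put $f(v)=\mathbb E\varphi(X(v))$ for $|v|<1$ and $f(v)=0$ otherwise. The function $\psi(v)=f(v)-\mathbb Ef(\gamma_1v)$ is bounded and vanishes unless $R^{-1}\le|v|\le R$. By dominated convergence, it is continuous at every $v$ such that $|gv|\ne1$ for all $g\in\bigcup_{n\ge0}\operatorname{supp}\mu^{*n}$. The remaining points meet each ray in a countable set, so they form a $\lambda$-null set. Since $|S_nv|\to\infty$, telescoping and (F3) give
$$f(rx)=\sum_{n\ge0}\mathbb E\psi(rS_nx)\longrightarrow\int\psi\,d\lambda .$$
So $X(rx)$ has a limit law $\kappa$ that does not depend on $x$. For $\varphi\ge0$ we have $f(rx)\le\sum_n\mathbb E\varphi(rS_nx)$, whence $\kappa\le\lambda$.

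By compactness, it remains to treat sequences $r_mx_m$ with $r_m\to0$ and unit vectors $x_m\to x$. By (2),
$$\sup_n\Big|\frac{S_nx_m}{S_nx}-1\Big|\le|x_m-x|+2R^2|x\wedge x_m|\sum_{n\ge0}|S_nx|^{-2}.$$
The series converges almost surely by (F2), so the right side tends to $0$. By (F3), the walk from $r_mx$ visits the annulus $\{v:|\log|v||\le2\eta\}$ with probability at most $4\eta/\chi+o(1)$. As $\eta$ is arbitrary, $(*)$ shows that $X(r_mx_m)-X(r_mx)\to0$ in probability. ∎

For a real quadratic form $q$ on $\mathbb R^2$, write $\|q\|=\max_{|x|=1}|q(x)|$.

**Lemma 3.** *There is $B>0$ such that, for every $B'>B$, there is $\delta\in(0,1)$ with*
$$\mathbb E\cos^2q(X(v))\le\tfrac23\qquad\text{whenever }0<|v|\le\delta\text{ and }B\le\|q\|\le B'.$$

*Proof.* By Lemma 2, $d\kappa=b(\theta,r)\,d\nu(\theta)\,dr$ with $b$ bounded and $1\le r\le R$. We claim that
$$\int\cos(2q)\,d\kappa=\int\!\!\int_1^R\cos\big(2r^2q(e^{i\theta})\big)\,b(\theta,r)\,dr\,d\nu(\theta)\longrightarrow0\quad\text{as }\|q\|\to\infty.$$
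It suffices to check this along sequences for which $q/\|q\|$ converges. Then $|q(e^{i\theta})|\to\infty$ for all but at most two directions $\theta$, and these are $\nu$-null by (F1). The Riemann–Lebesgue lemma in the variable $r^2$ and dominated convergence prove the claim.

Choose $B$ so that $\int\cos^2q\,d\kappa\le0.6$ for $\|q\|\ge B$. The functions $\cos^2q$ with $\|q\|\le B'$ are equicontinuous on $\{1\le|v|\le R\}$, so the convergence in Lemma 2 is uniform over them. ∎

## 3. Twins

For $g,g'\in G$ put $E=g^{-1}g'-I$ and $q_E(v)=v\wedge Ev$. The linear map $E\mapsto q_E$ is injective on traceless matrices, which form the tangent space of $G$ at $I$. Hence there is $C_1\ge1$ such that, whenever $d(g,g')$ is small enough,
$$d(g,g')/C_1\le\|q_E\|\le\|E\|\le C_1\,d(g,g').\tag{3}$$

Let $D\ge2$. A *twin pair of length $n$ and level $j$* is a pair of random words $W,W'$, each with law $\mu^{\otimes n}$, whose products $g,g'$ always satisfy $d(g,g')\le2D^{-j}$. Products are taken from right to left, as in $S_n$. The *weight* of the pair is $\mathbb P\big(d(g,g')>D^{-j-1}\big)$.

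**Lemma 4.** *Let $D$ be a sufficiently large constant. For all large $n$ there is a family of twin pairs of length $n$, of total weight at least $h/(40\chi)$, whose levels $j$ have the following property: the numbers $j\log D$ lie in $[hn/10,\,2Ln]$ and differ pairwise by at least $6\chi n$.*

*Proof.* For $j\ge1$, let $\mathcal Q_j$ be the Voronoi partition of a maximal $D^{-j}$-separated subset of $G$. Each cell contains an open ball of radius $D^{-j}/2$ and has diameter at most $2D^{-j}$. Balls of radius $r\le2$ have Haar measure comparable to $r^3$. So there is $C_0$, depending only on the metric, such that a ball of radius $D^{-j-1}$ meets at most $C_0$ cells of $\mathcal Q_{j+1}$, and a ball of radius $2D^{-j}$ meets at most $C_0D^3$.

Let $W$ have law $\mu^{\otimes n}$ and product $g$. Let $H_j$ be the entropy of the cell $\mathcal Q_j(g)$ containing $g$, and put
$$j_0=\Big\lceil\frac{hn}{10\log D}\Big\rceil,\qquad j_1=\Big\lfloor\frac{2Ln}{\log D}\Big\rfloor.$$
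By separation, $H_{j_1}=H(\mu^{*n})\ge hn$ for large $n$.

The Haar measure of $\{\|g\|\le s\}$ is proportional to the area of a hyperbolic disc of radius $2\log s$, so it is $O(s^2)$. Therefore $\{\|g\|\le e^{2\chi n}\}$ meets $O(e^{4\chi n}D^{3j_0})$ cells of $\mathcal Q_{j_0}$. By (F2), $g$ lies outside this set with exponentially small probability, and $g$ takes at most $|\operatorname{supp}\mu|^n$ values. Since $h\ge1000\chi$, we get
$$H_{j_0}\le4\chi n+0.3hn+O(1)\le0.4hn.$$

For $j_0\le j<j_1$, sample $W'$ from $\mu^{\otimes n}$ conditioned on its product $g'$ lying in $\mathcal Q_j(g)$. This gives a twin pair of level $j$; let $p_j$ be its weight. Given $g'$, the law of $g$ is $\mu^{*n}$ conditioned on their common cell. Hence
$$H_{j+1}-H_j\le H\big(\mathcal Q_{j+1}(g)\mid\mathcal Q_j(g)\big)=H\big(\mathcal Q_{j+1}(g)\mid g'\big)\le\log(2C_0)+3p_j\log D.$$
The last step is Fano's argument. Revealing whether $d(g,g')>D^{-j-1}$ costs at most $\log2$. It leaves at most $C_0D^3$ possible cells if the answer is yes, and at most $C_0$ otherwise.

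Take $D$ so large that $2L\log(2C_0)/\log D\le h/10$. Summing over $j$ gives
$$0.6hn\le0.1hn+3\log D\sum_jp_j,\qquad\text{so}\qquad\sum_jp_j\ge\frac{hn}{6\log D}.$$
Keep the residue class of $j$ modulo $\lceil6\chi n/\log D\rceil$ with the largest total weight. That weight is at least $hn/(36\chi n+6\log D)$, which exceeds $h/(40\chi)$ for large $n$. ∎

**Constants.** Put $\xi_0=(2eR)^{-2}$ and take $B$ from Lemma 3. Fix $D\ge C_1B/\xi_0$ large enough for Lemma 4. Put $B'=2C_1D^2$ and take $\delta$ from Lemma 3.

From now on $N$ is a large frequency and $U=\log N$. Implied constants, and the meaning of "large", may depend on $\mu$ and the constants just fixed. They do not depend on $N$ or on the starting vector of the walk.

**The schedule.** Let $K=\lfloor30L/h\rfloor$. Apply Lemma 4 to every power $n$ of $K$ in $[U^{1/4},U^{3/4}]$, and list all the resulting twin pairs by increasing level. For $l=1,\dots,k$, let the $l$-th pair have length $n_l$, level $j(l)$, weight $p(l)$ and products $g_l,g_l'$. Put
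$$E_l=g_l^{-1}g'_l-I,\qquad T_l=D^{1+j(l)/2}.$$
For large $N$ the following hold.

- **(S1)** $k=O(\log U)$, and $hU^{1/4}/20\le\log T_l=O(U^{3/4})$.
- **(S2)** $T_{l+1}\ge e^{3\chi n_l}\,T_l$.
- **(S3)** $\sum_lp(l)\ge12\log U$.
- **(S4)** $T_l^2\|E_l\|\le B'$ always, and $T_l^2\|q_{E_l}\|\ge B/\xi_0$ with probability at least $p(l)$.

Property (S1) follows from the range of the levels, since each $n$ contributes at most $1+L/(3\chi)$ pairs. For two pairs of the same length, (S2) is the spacing in Lemma 4. In passing from length $n$ to length $Kn$, the number $j\log D$ grows by at least $hKn/10-2Ln\ge0.9Ln\ge6\chi n$, which again gives (S2). For (S3), there are at least $\frac{\log U}{2\log K}-1$ values of $n$, and by (1) each contributes weight at least $25\log K$. Property (S4) follows from (3).

## 4. Exchanging words for their twins

Fix $v$ with $0<|v|<1$, and let $\varepsilon_1,\dots,\varepsilon_k\in\{0,1\}$ be independent fair bits. We build two sequences of letters, which drive two walks $(v_t)$ and $(w_t)$ starting at $v$. For $l=1,\dots,k$, *round $l$* has two steps.

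1. While $|v_t|<T_l$, append the same fresh letter of law $\mu$ to both sequences. Let $t_l$ be the time at which this stops.
2. Draw a fresh copy $(W_l,W'_l)$ of the $l$-th twin pair. Append $W_l$ to the first sequence. To the second, append $W_l$ if $\varepsilon_l=0$ and $W'_l$ if $\varepsilon_l=1$.

After round $k$, append common fresh letters forever.

Each sequence is a concatenation of words whose lengths are determined by the past and whose letters, given the past, are independent with law $\mu$. So each sequence is i.i.d. with law $\mu$, and **both walks have the law of $(S_tv)_{t\geq0}$.**

Independently, choose $T$ with $\log T$ uniform in $[U/2,\,U/2+1]$. Let $\mathcal F$ be generated by all the random choices except the bits, so that the bits are independent of $\mathcal F$. The walk $(v_t)$ is $\mathcal F$-measurable, and so are
$$z_l=q_{E_l}(v_{t_l}),\qquad\tau=\min\{t:|v_t|\ge T\}.$$
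Put $\eta=U^{-3}$. Let $\Omega\in\mathcal F$ be the event that

- **(a)** $\|g_l\|\le e^{2\chi n_l}$ for all $l$;
- **(b)** $|v_{t_1+t}|\ge T_1^{1/2}e^{\chi t/2}$ for all $t\ge0$;
- **(c)** $\big|\log|v_t|-\log T\big|>2\eta$ for all $t$.

Condition (b) is automatic for $t\le\log T_1/(2\log R+\chi)$. So by (F2) and (S1), conditions (a) and (b) fail with probability $O(e^{-c'U^{1/4}})$ for some $c'>0$. When (b) holds, only $O(U)$ times $t$ have $\log|v_t|\in[U/2-1,\,U/2+2]$. Averaging over $T$, condition (c) then fails with probability $O(\eta U)$. Hence
$$\mathbb P(\Omega^c)=O(U^{-2}).\tag{4}$$

Let $A_l$ be the event that the bounds in (a) hold for $g_1,\dots,g_l$, with $A_0$ the whole space. For large $N$,
$$\text{on }A_{l-1},\text{ round }l\text{ starts at modulus at most }\delta T_l,\text{ and so }|v_{t_l}|\le RT_l.\tag{5}$$
This is clear for $l=1$. Inductively, on $A_l$ round $l$ ends at modulus at most $Re^{2\chi n_l}T_l$. By (S2) this is at most $Re^{-\chi n_l}T_{l+1}\le\delta T_{l+1}$.

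In particular, by (S4), on $\Omega$ we have
$$|z_l|\le\|E_l\|\,|v_{t_l}|^2\le R^2B'.\tag{6}$$

**Lemma 5.** *On $\Omega$, for every value of the bits, $(w_t)$ first reaches modulus at least $T$ at time $\tau$, and*
$$\arg w_\tau=\arg v_\tau+|v_\tau|^{-2}\Big(\sum_{l=1}^k\varepsilon_lz_l+O(U^{-2})\Big).$$

*Proof.* Let $(u_t)$ start at $v$ and follow the same letters as $(v_t)$, except that on leaving time $t_l$ it is first multiplied by $I+\varepsilon_lE_l$. Call this multiplication the $l$-th *kick*. Since $g'_l=g_l(I+E_l)$, we have $u_t=w_t$ except at times strictly inside the $k$ inserted words.

We track $\zeta=u_t/v_t-1$ and $y=v_t\wedge u_t$. Both vanish until the first kick.

- By (2), applying a letter leaves $y$ unchanged and changes $\zeta$ by at most $2R^2|y|\,|v_t|^{-2}$.
- The $l$-th kick changes $\zeta$ by at most $\|E_l\|(1+|\zeta|)$. By (6), it changes $y$ by
$$\varepsilon_l\big(z_l+v_{t_l}\wedge E_l(u_{t_l}-v_{t_l})\big)=\varepsilon_lz_l+O(|\zeta|).$$

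As long as $|\zeta|\le\eta$, we therefore have $y=O(k)$. By (b) and (S4), the total change in $\zeta$, up to and including the next move, is then at most
$$O(k)\sum_{t\ge t_1}|v_t|^{-2}+O(kT_1^{-2})=O(k/T_1).$$
This is less than $\eta$ by (S1). By induction $|\zeta|\le\eta$ at all times. After the last kick, $y=\sum_l\varepsilon_lz_l+O(k\eta)$.

Until the end of round $k$, both $|v_t|$ and $|w_t|$ are at most $2R^{n_k+1}T_k=e^{O(U^{3/4})}<T$. From then on $w_t=u_t$, so (c) and $(*)$ give the first assertion. Finally,
$$\arg(1+\zeta)=(1+O(\eta))\operatorname{Im}\zeta=(1+O(\eta))\,y/|v_\tau|^2$$
at time $\tau$, and $k\eta=O(U^{-2})$. ∎

**Lemma 6.** *For every $\xi\in[\xi_0,1]$,*
$$\mathbb E\Big[1_\Omega\prod_{l=1}^k\cos^2(\xi z_l)\Big]\le U^{-4}.$$

*Proof.* Condition on the first $l-1$ rounds, and suppose that $A_{l-1}$ holds. By (5), the first walk starts round $l$ at a point $x$ with $|x|\le\delta T_l$. The vector $v_{t_l}/T_l$ has the law of $X(x/T_l)$ and is independent of $E_l$. Moreover
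$$\xi z_l=q(v_{t_l}/T_l),\qquad\text{where }q=\xi T_l^2q_{E_l}.$$
By (S4), $B\le\|q\|\le B'$ with probability at least $p(l)$. By Lemma 3, the conditional expectation of $\cos^2(\xi z_l)$ is at most $1-p(l)/3$. Since $\Omega\subset A_k\subset\dots\subset A_0$, induction on $l$ bounds the expectation in the lemma by $\prod_l(1-p(l)/3)$. By (S3) this is at most $U^{-4}$. ∎

## 5. Proof of Theorem 1

Let $\omega$ be the angular marginal of $\kappa$. It suffices to prove that $\omega$ is absolutely continuous. Indeed, Lemma 2 gives $\omega\le(\log R/\chi)\,\nu$, so the absolutely continuous part $\nu_{ac}$ of $\nu$ is then nonzero. Convolution with $\mu$ preserves both absolute continuity and singularity, so $\mu*\nu_{ac}=\nu_{ac}$. Uniqueness in (F1) gives $\nu=\nu_{ac}$.

Take a smooth even function $\beta$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Define a Schwartz function $\Psi$ by
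$$\widehat\Psi(\xi)=\int\Psi(x)e^{-i\xi x}\,dx=\beta(\xi)-\beta(2\xi).$$
Then $\widehat\Psi$ is supported in $\{\frac12\le|\xi|\le2\}$. Let $\Psi_N$ be the periodization of $N\Psi(Nx)$ on $\mathbb R/\pi\mathbb Z$. We show that, for large $N$,
$$\|\Psi_N*\omega\|_1=O\big((\log N)^{-3/2}\big).\tag{7}$$
Given (7), the series $\sum_{m\ge1}\Psi_{2^m}*\omega$ converges in $L^1$. Its sum has the same Fourier coefficients as $\omega$, with finitely many exceptions. So $\omega$ is absolutely continuous.

To prove (7), let $\rho_v$ be the law of the direction of $(w_t)$ when it first reaches modulus at least $T$. This is the average over $T$ of the law of $\arg X(v/T)$. By Lemma 2, $\rho_v\to\omega$ weakly as $v\to0$ with $N$ fixed. It therefore suffices to prove (7) for $\rho_v$, uniformly in $v$.

Condition on $\mathcal F$. Put $a=N/|v_\tau|^2\in[(eR)^{-2},1]$, and let $\sigma$ be the conditional law on $\mathbb R$ of $a\sum_l\varepsilon_lz_l$. On $\Omega$, Lemma 5 says that the direction in question is
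$$\arg v_\tau+\frac1N\Big(a\sum_l\varepsilon_lz_l+O(U^{-2})\Big).$$
Translating $\Psi_N$ by $s$ changes it by $O(N|s|)$ in $L^1$, and periodization does not increase $L^1$ norms. Using (4) and rescaling by $N$, we obtain
$$\|\Psi_N*\rho_v\|_1\le\mathbb E\big[1_\Omega\,\|\Psi*\sigma\|_{L^1(\mathbb R)}\big]+O(U^{-2}).$$

On $\Omega$, the measure $\sigma$ is supported in $[-U/2,U/2]$, by (6) and (S1). So the region $|x|>U$ contributes $O(U^{-2})$ to $\|\Psi*\sigma\|_{L^1(\mathbb R)}$. On $[-U,U]$ we use Cauchy–Schwarz and Plancherel. We have $|\widehat\sigma(\xi)|=\prod_l|\cos(a\xi z_l/2)|$, and $a\xi/2\in[\xi_0,1]$ for $\xi\in[\frac12,2]$. Hence
$$\int_{-U}^U|\Psi*\sigma|\le\sqrt{2U}\,\|\Psi*\sigma\|_2\le O(\sqrt U)\Big(\int_{\xi_0}^1\prod_l\cos^2(\xi z_l)\,d\xi\Big)^{1/2}.$$
Taking expectations, Jensen's inequality and Lemma 6 give
$$\|\Psi_N*\rho_v\|_1\le O(\sqrt U)\,(U^{-4})^{1/2}+O(U^{-2})=O(U^{-3/2}).$$
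This proves (7), and with it Theorem 1 and Theorem A. ∎
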